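\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ev}{\mathrm{e}}
\newcommand{\od}{\mathrm{o}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}
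\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\title{The Maxey--Riley equation as small particle limit of the Navier--Stokes equations and application to lift in shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a rigid ball of radius $\eps$ moving freely in a Navier--Stokes fluid in $\RR^3$. As long as the undisturbed flow is smooth, we prove that for every weak solution with well-prepared data the ball obeys the Maxey--Riley equation, including added mass, Basset's history force and Fax\'en's corrections. The relative error is $O(\eps)$, uniformly in the density of the ball from bubbles up to particles of finite Stokes number. We also identify the leading term of the error through the linearized Navier--Stokes equations. Applied to a shear flow, this yields a lift force of Saffman's type and shows that the error estimate is optimal.
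\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Small particles in a flow are rarely computed by resolving the fluid around them. One solves an equation for the particle alone, and the standard choice is that of Maxey and Riley \cite{MR} and Gatignol \cite{Gat}. It is meant to replace the following problem. A homogeneous rigid ball with center $X(t)$, radius $\eps$, volume $|B|=\frac43\pi\eps^3$ and density $\rho>0$ moves in a fluid of unit density and viscosity:
\begin{equation}\label{FSI}
\begin{cases}
\partial_t u_\eps+(u_\eps\cdot\nabla)u_\eps-\Delta u_\eps+\nabla p_\eps=0,\quad \Div u_\eps=0 &\text{in }\RR^3\setminus \overline{B_\eps(X)},\\[0.3em]
u_\eps=V+\omega\times(x-X),\quad \dot X=V &\text{in }\overline{B_\eps(X)},\\[0.3em]
\rho|B|\dot V=(\rho-1)|B|g+\int_{\partial B_\eps(X)}(2\DD u_\eps-p_\eps I)n\dd S,\\[0.3em]
\frac25\rho|B|\eps^2\dot\omega=\int_{\partial B_\eps(X)}(x-X)\times(2\DD u_\eps-p_\eps I)n\dd S.
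\end{cases}
\end{equation}
Here $\DD$ is the symmetric gradient, $n$ points into the fluid, and $g=g(t)$ is gravity or any other spatially uniform acceleration. The hydrostatic pressure has been subtracted.

Let $u$ be the flow without the ball. The Maxey--Riley equation predicts that the center follows the solution $Y(t)$ of
\begin{equation}\label{MR}
\rho|B|\ddot Y=(\rho-1)|B|g+|B|\frac{Du}{Dt}-\frac{|B|}{2}\ddt\Big(\dot Y-u-\frac{\eps^2}{10}\Delta u\Big)-6\pi\eps\big(W_Y+\eps\,\partial_t^{1/2}W_Y\big),
\end{equation}
where $u$ and its derivatives are evaluated at $(t,Y(t))$, $\frac{Du}{Dt}=\partial_tu+(u\cdot\nabla)u$, and
\[
W_Y=\dot Y-u-\frac{\eps^2}{6}\Delta u,\qquad \partial_t^{1/2}W(t)=\ddt\int_0^t\frac{W(\sigma)}{\sqrt{\pi(t-\sigma)}}\dd\sigma .
\]
The forces in \eqref{MR} are buoyancy, the force of the undisturbed flow, added mass, Stokes' drag and Basset's history force. The terms containing $\Delta u$ are Fax\'en's corrections, and $W_Y$ is called the slip velocity.

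The importance of these forces depends on the response time $\tau=(2\rho+1)\eps^2/9$ of the ball. Suppose first that $\rho$ is fixed. After a kick, or under rapid forcing, the slip varies on the time scale $\eps^2$, and then inertia, drag and history force all have the same size. On time scales of order one the slip is $O(\eps^2)$ and the history force changes it by $O(\eps^3)$. If instead $\rho\sim\eps^{-2}$, then $\tau\sim1$, the slip is of order one, and the history force is a correction of order $\eps$.

Equation \eqref{MR} is obtained by discarding the convective terms in the equation for $u_\eps-u$. To our knowledge, it has remained open whether solutions of \eqref{FSI} actually obey it, and with which accuracy. We answer both questions, in all the regimes above.

\begin{thm}[See Theorem~\ref{main}]
Let $u$ be smooth on $[0,T]$ and let $\tau$ be bounded. Then for every weak solution of \eqref{FSI} with well-prepared data,
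\[
\|\dot X-\dot Y\|_{L^2(0,T)}\le C\eps\kappa,\qquad \kappa=\tau+\tau^{1/2}|W_Y(0)|,
\]
where $\kappa$ is the natural size of the slip in $L^2(0,T)$. For vanishing initial slip, the leading term of the error is a force determined by the Navier--Stokes equations linearized at $u$.
\end{thm}

We then compute this force for short times in a shear flow (Theorem~\ref{thm:lift}), and find that it does not vanish. Hence \eqref{MR} gives the correct history force when the slip varies rapidly. On the time scale of the undisturbed flow, it misses in general a force of the same order as the history force.

Our strategy comes from the work of Bella, Lemming, Marziani and Oschmann \cite{BLMO} on flow past many fixed holes. There, smooth fields are made admissible by adding exterior Stokes solutions, which generate the drag, and the relative energy is used to compare with a strong solution. Such test functions go back to \cite{CM,All}. Two changes are needed here. First, we also use the \emph{unsteady} exterior problem, which is the source of the memory. Second, the relative energy controls the velocity of the ball only up to a loss of $\eps^{-1/2}$. We recover this factor by testing with a corrector that runs backward in time, and by exploiting its parity. This is a rigorous form of the reciprocal theorem used in \cite{MR,LB}.

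\medskip
\noindent\textbf{State of the art.}
The history force on a sphere in the linear Stokes equations is due to Boussinesq \cite{Bou} and Basset \cite{Bas}, and \cite{MR,Gat} extended it formally to nonuniform flows. Taking \eqref{MR} as given, well-posedness and long-time behavior were studied in \cite{FH,LFH}. In \cite{PVG} the history term is treated as a boundary condition for a one-dimensional heat equation, a point of view that we also use.

Corrections to \eqref{MR} caused by convection have been found by matched asymptotic expansions. We mention Saffman's lift \cite{Saf}, the inertial migration studied by Schonberg and Hinch \cite{SH}, the modified history force of Lovalenti and Brady \cite{LB}, and the memory kernels in linear flows of Candelier, Mehlig and Magnaudet \cite{CMM}. Our problem \eqref{outer} is the outer problem of this formal theory, written for a general flow.

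Rigorous work on \eqref{FSI} as $\eps\to0$ has concentrated on the effect of the body on the fluid. This effect vanishes in the limit, see \cite{LT,HI} for one body and \cite{FRZ,BFRZ2} for many. The velocity of very heavy small bodies is estimated in \cite{BN,BFRZ1}. For a quasi-static fluid, Stokes' drag law is derived for many inertial spheres in \cite{HMS}; in that model there is neither added mass nor memory. We know of no earlier derivation of these two forces, of Fax\'en's correction, or of Saffman's lift from the time-dependent nonlinear system \eqref{FSI}.

\paragraph{Organization of the paper.} Section~\ref{sec:setting} contains the definitions and Theorem~\ref{main}, which is proved in Section~\ref{sec:proof}. In Section~\ref{sec:lift} we apply it to shear flows.

\paragraph{Notation.}
\begin{enumerate}[label=$(\alph*)$]
\item $B=B_\eps(0)$, $\chi_B$ is its characteristic function, and $\vp_B=\fint_B\vp$.
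\item Spatial integrals without a domain are over $\RR^3$, and $\|\cdot\|_p$ is the norm of $L^p(\RR^3)$. We write $L^p_t$ for $L^p(0,T)$, $L^2_tH^1$ for $L^2(0,T;H^1(\RR^3))$, and so on.
\item $f^\ev(y)=\frac12(f(y)+f(-y))$ and $f^\od=f-f^\ev$ are the even and odd parts of $f$.
\item $\PP$ is the Leray projection on $\RR^3$, $G_t$ is the heat kernel, and $(k*f)(t)=\int_0^tk(t-\sigma)f(\sigma)\dd\sigma$.
\item $d(y)=|y|+\eps$ and $\Gamma(y)=d(y)^{-1}(1+|y|)^{-2}$. Note that $\|\Gamma\|_2$ is bounded uniformly in $\eps$.
\item Constants in $\lesssim$ and $O(\cdot)$ depend only on $u$, $T$, the number $M$ in \eqref{ass}, and on test functions that have been fixed. We always take $\eps\le1$.
\end{enumerate}

\section{Setting of the problem and main result}\label{sec:setting}

Fix $T>0$ and a solution $u$ of the unforced Navier--Stokes equations on $[0,T]\times\RR^3$ with $u\in C^1([0,T];H^j(\RR^3))$ for all $j$. We set
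\[
\tau=\frac{2\rho+1}{9}\eps^2,\qquad \beta=\frac{2(\rho-1)}{9}\eps^2=\tau-\frac{\eps^2}{3}.
\]
Thus $6\pi\eps\tau=(\rho+\frac12)|B|$ and $6\pi\eps\beta=(\rho-1)|B|$. Moreover $\eps^2\le9\tau$ and $|\beta|\le2\tau$.

\subsection{Solution concepts}

We follow the ball and write $v(t,y)=u_\eps(t,X(t)+y)$. Let
\[
\cH=\{\vp\in L^2(\RR^3;\RR^3):\Div\vp=0,\ \DD\vp=0\text{ in }B\},\qquad \cV=\cH\cap H^1(\RR^3;\RR^3).
\]
We equip $\cH$ with the scalar product $(\vp,\psi)_\rho=\int_{\RR^3\setminus B}\vp\cdot\psi+\rho\int_B\vp\cdot\psi$ and the corresponding norm $\|\cdot\|_\rho$. The pairing of $\cV'$ and $\cV$ that extends this product is denoted by $\langle\cdot,\cdot\rangle$.

\begin{defin}[Finite energy weak solution to \eqref{FSI}]\label{def:weak}
Let $X_0\in\RR^3$ and $v_0\in\cH$. A field $v\in L^\infty_t\cH\cap L^2_t\cV$, together with $V=v_B$ and $X(t)=X_0+\int_0^tV$, is a \emph{finite energy weak solution} if $v(0)=v_0$ and the following hold for almost all $t\in(0,T)$.
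\begin{enumerate}[label=(\roman*)]
\item \emph{Momentum equation.} For all $\vp\in C^1([0,T];\cV)$,
\begin{equation}\label{mom}
\big[(v,\vp)_\rho\big]_0^t=\int_0^t\Big(\langle\partial_t\vp,v\rangle-\int\nabla v:\nabla\vp-\int((v-V)\cdot\nabla)v\cdot\vp+6\pi\eps\beta\,g\cdot\vp_B\Big).
\end{equation}
\item \emph{Energy inequality.}
\begin{equation}\label{energy}
\frac12\|v(t)\|_\rho^2+\int_0^t\|\nabla v\|_2^2\le\frac12\|v_0\|_\rho^2+6\pi\eps\beta\int_0^tg\cdot V.
\end{equation}
\end{enumerate}
\end{defin}

\begin{rmk}
See \cite{Ser} for the existence theory; uniqueness is not known. The ball does not contribute to the convective term in \eqref{mom}, so this term carries no density. Mollifying in time and using $(v\cdot\nabla)v\in L^2_tL^1$, one extends \eqref{mom} to all test functions in
\[
\cT=L^2_t\cV\cap H^1(0,T;\cV')\cap L^\infty((0,T)\times\RR^3)\subset C([0,T];\cH).
\]
\end{rmk}

\begin{defin}[Solution to \eqref{MR}]
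A curve $Y\in C^1([0,T];\RR^3)$ solves \eqref{MR} with data $(X_0,W_0)$ if $Y(0)=X_0$, $W_Y(0)=W_0$, and \eqref{MR} holds after integration over $(0,t)$ for every $t$. We use the same definition when a given force is added to the right-hand side.
\end{defin}

Existence and uniqueness of $Y$ are recalled in Lemma~\ref{lem:comp}.

\subsection{Well-prepared data and the main result}

For a smooth solenoidal field $a$ put $\bar a=\fint_{\partial B}a$ and $\bar\omega=\frac12\fint_B\curl a$. We define $s=\cS a$ by
\begin{equation}\label{defS}
s=\bar a+\bar\omega\times y-a\ \text{ in }\overline B,\qquad -\Delta s+\nabla p=0,\ \Div s=0\ \text{ in }\RR^3\setminus\overline B,\qquad s\to0\text{ at infinity}.
\end{equation}
This is the classical disturbance created by a force-free and torque-free ball in the flow $a$.

\begin{defin}[Well-prepared initial data]
Let $X_0,W_0\in\RR^3$, $\kappa=\tau+\tau^{1/2}|W_0|$, and $a_0=u(0,X_0+\cdot)$. The datum $v_0$ is \emph{well-prepared} if
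\[
v_0=a_0+\cS a_0+\tfrac32\PP(\chi_BW_0)+r_0,\qquad \|r_0\|_\rho\le\eps^2\kappa .
\]
\end{defin}

The field $\frac32\PP(\chi_BW_0)$ is the potential flow around a ball with velocity $W_0$. So the ball is carried by the flow and receives a kick at time zero. Some assumption of this kind is unavoidable, since \eqref{MR} contains no information about the initial disturbance other than $W_0$. Throughout we assume
\begin{equation}\label{ass}
\tau+|W_0|+\|g\|_{L^\infty_t}\le M .
\end{equation}
In particular $\eps^2\lesssim\kappa\lesssim\tau^{1/2}$. Apart from \eqref{ass}, the quantities $\rho$, $W_0$ and $g$ may depend on $\eps$.

To describe the error in \eqref{MR}, suppose that along a sequence $\eps\to0$
\begin{equation}\label{regime}
X_0\text{ and }g\text{ are fixed},\qquad W_0=0,\qquad \tau\to\tau_*,\qquad \eps^2/\tau\to\theta .
\end{equation}
A fixed density gives $\tau_*=0$ and $\theta=9/(2\rho+1)$, and a fixed response time gives $\theta=0$. Let $k_*(t)=\tau_*^{-1}e^{-t/\tau_*}$, understood as the Dirac mass if $\tau_*=0$. Define $(X_*,W_*)$ by
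\begin{equation}\label{Xstar}
\dot X_*=u(t,X_*)+\tau_*W_*,\qquad X_*(0)=X_0,\qquad W_*=\Big(1-\frac\theta3\Big)k_**\Big(g-\ddt u(t,X_*)\Big).
\end{equation}
If $\tau_*=0$, then $X_*$ is a fluid trajectory. Otherwise it solves $\tau_*\ddot X_*=u-\dot X_*+\tau_*g$. For $F\in L^2_t$ and a symmetric trace-free matrix $D$, let
\[
\cQ[F](t)=\PP\int_0^tG_{t-\sigma}F(\sigma)\dd\sigma,\qquad \Sigma[D](y)=-\frac52\frac{(y\cdot Dy)\,y}{|y|^5}.
\]
These are the unsteady Stokes flow of a point force and the steady Stokes flow of a force dipole. We set
\[
a_*(t,y)=u(t,X_*+y)-\dot X_*,\qquad q_*=6\pi\cQ[W_*],\qquad s_*=\theta\,\Sigma[\DD u(t,X_*)],
\]
and consider, in the sense of distributions, the linear problem
\begin{equation}\label{outer}
\begin{gathered}
\partial_tz-\Delta z+\nabla p=-J_*,\qquad \Div z=0,\qquad z(0)=0,\\
J_*=\partial_ts_*+(a_*\cdot\nabla)w_*+(w_*\cdot\nabla)a_*,\qquad w_*=q_*+s_*+z .
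\end{gathered}
\end{equation}

\begin{thm}\label{main}
There are $\eps_0,C>0$, depending only on $u$, $T$ and $M$, with the following property. Let $\eps\le\eps_0$, assume \eqref{ass}, and let $(v,X)$ be any finite energy weak solution with well-prepared data.
\begin{enumerate}[label=$(\alph*)$]
\item The solution $Y$ of \eqref{MR} with data $(X_0,W_0)$ satisfies
\[
\|\dot X-\dot Y\|_{L^2(0,T)}+\|X-Y\|_{L^\infty(0,T)}\le C\eps\kappa .
\]
\item Assume also \eqref{regime}. Then \eqref{outer} has a unique solution $z\in L^2_tH^1$. Its even part belongs to $L^2_tH^2$, so that $Z(t)=z^\ev(t,0)$ defines a function in $L^2_t$. Let $Y^\sharp$ solve \eqref{MR} with the additional force $6\pi\eps^2\tau Z$. Then, as $\eps\to0$,
\[
\frac{X-Y^\sharp}{\eps\tau}\to0\quad\text{uniformly on $[0,T]$ and weakly in }H^1(0,T).
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Let $\rho$ and $W_0\neq0$ be fixed. Then the slip has size $\eps$ in $L^2_t$, and the error in $(a)$ is $O(\eps^2)$. The same relative accuracy is reached for $W_0=0$ and $g=g_0(t/\eps^2)$, where the slip is $O(\eps^2)$ and the error is $O(\eps^3)$. In both cases added mass and history force enter at leading order, so the theorem justifies them with their exact coefficients. Fax\'en's term $\eps^2\Delta u/6$ is resolved whenever $\eps\kappa\ll\eps^2$. The term $\eps^2\Delta u/10$ lies below the error.
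\end{rmk}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

We first construct two correctors. Proposition~\ref{prop1} then compares $v$ with the corrected flow by relative energy, and Proposition~\ref{prop2} turns this into a sharp bound for the velocity of the ball. Proposition~\ref{prop3} identifies the limit of the rescaled error.

\subsection{Special test functions}

\begin{lem}[Steady corrector]\label{lem:S}
Let $a$ be smooth and solenoidal with $\|a\|_{C^2(\RR^3)}\le1$. Then $s=\cS a$ is a solenoidal field in $H^1(\RR^3)$, and
\begin{gather}
\int\nabla s:\nabla\vp=0\qquad\text{for all }\vp\in\cV,\label{S1}\\
|s|+d|\nabla s|\lesssim\eps^3d^{-2},\qquad |s^\ev|+d|\nabla s^\ev|\lesssim\eps^4d^{-2}.\label{S2}
\end{gather}
Moreover $\eps^{-3}s-\Sigma[\DD a(0)]\to0$ in $L^1_{\rm loc}$ as $\eps\to0$, uniformly in $a$.
\end{lem}

\begin{proof}
By Fax\'en's laws \cite{KK}, the force and torque exerted on the ball by a decaying exterior Stokes flow $s$ are multiples of $\int_{\partial B}s$ and $\int_{\partial B}y\times s$. Both integrals vanish by the choice of $\bar a$ and $\bar\omega$. Since $\int\nabla s:\nabla\vp=2\int_{\RR^3\setminus B}\DD s:\DD\vp$, integration by parts gives \eqref{S1}.

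For $\eps=1$, Schauder estimates and the decay of exterior Stokes flows with zero net force \cite[Chapter~V]{Gal} give $|\cS a|+d|\nabla\cS a|\lesssim d^{-2}\|a\|_{C^2(\overline B)}$. We apply this to $a(\eps\,\cdot)$ minus its first-order Taylor polynomial at $0$, whose $C^2$ norm on the unit ball is $O(\eps^2)$. Since $\cS$ annihilates rigid motions, we obtain
\[
s=\cS(Dy)+s',\qquad D=\DD a(0),\qquad |s'|+d|\nabla s'|\lesssim\eps^4d^{-2}.
\]
The field $\cS(Dy)$ is odd. It equals $-Dy$ in $B$, and outside $B$ it equals
\[
\eps^3\Sigma[D](y)-\eps^5\Big(\frac{Dy}{|y|^5}-\frac52\frac{(y\cdot Dy)\,y}{|y|^7}\Big).
\]
The remaining claims follow, the last one by dominated convergence.
\end{proof}

For $\sigma>0$ let $h_\sigma(t)=\sigma(4\pi t^3)^{-1/2}e^{-\sigma^2/4t}$. This is a probability density on $(0,\infty)$ with Laplace transform $e^{-\sigma\sqrt\lambda}$.

\begin{lem}[Response kernel]\label{lem:k}
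There is a continuous function $k$ on $[0,\infty)$ with $0\le k\le1/\tau$ and $\int_0^\infty k=1$ such that, for $\ell\in L^2_t$, the solution of
\begin{equation}\label{BBO}
\tau\dot W+\eps\,\partial_t^{1/2}W+W=\ell,\qquad W(0)=W_0,
\end{equation}
is $W=\tau kW_0+k*\ell$. Under \eqref{regime}, $k*f\to k_**f$ in $L^2_t$ for every $f\in L^2_t$.
\end{lem}

\begin{proof}
Put $k(t)=\int_0^{t/\tau}e^{-\sigma}h_{\eps\sigma}(t-\tau\sigma)\dd\sigma\ge0$. Its Laplace transform is $\hat k=(1+\eps\sqrt\lambda+\tau\lambda)^{-1}$. This gives $\int k=1$, the formula for $W$, and the identity
\[
\tau k(t)+\int_0^t\Big(1+\frac{\eps}{\sqrt{\pi(t-\sigma)}}\Big)k(\sigma)\dd\sigma=1 .
\]
Hence $k\le1/\tau$ and $k$ is continuous. The last claim follows from Plancherel's theorem, since $\hat k$ converges boundedly to $(1+\tau_*\lambda)^{-1}$ on the imaginary axis.
\end{proof}

\begin{lem}[Unsteady corrector]\label{lem:q}
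Let $W$ solve \eqref{BBO} and put $K=\|\ell\|_{L^2_t}+\tau^{1/2}|W_0|$. There is an even field $q\in\cT$ with $q=W$ in $B$, $q(0)=\frac32\PP(\chi_BW_0)$, and
\begin{equation}\label{qeq}
\langle\partial_tq,\vp\rangle+\int\nabla q:\nabla\vp=6\pi\eps\,\ell\cdot\vp_B\qquad\text{for all }\vp\in\cV .
\end{equation}
The following estimates hold:
\begin{gather}
\|W\|_{L^2_t}\le K,\qquad \|W\|_{L^\infty_t}\le\tau^{-1/2}K,\label{q1}\\
\|q(\cdot,y)\|_{L^p_t}\lesssim\eps\,\Gamma(y)\|W\|_{L^p_t}\quad\text{for }p=2,\infty,\label{q2}\\
\sup_t\|q\|_\rho+\|\nabla q\|_{L^2_tL^2}\lesssim\eps^{1/2}K,\qquad \big\||y|\nabla q\big\|_{L^2_tL^2}\lesssim\eps K.\label{q3}
\end{gather}
If $\mu_\eps>0$ and $W/\mu_\eps\to F$ in $L^2_t$ as $\eps\to0$, then $q/(\eps\mu_\eps)\to6\pi\cQ[F]$ in $L^2_tL^2$.
\end{lem}

\begin{proof}
\step{Step 1: Reduction to the heat equation.}
By the variational theory of parabolic equations, there is a unique field $m\in L^2_tH^1$, constant in space on $B$, with $m(0)=\chi_BW_0$ and
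\begin{equation}\label{heat}
\ddt\Big(\int_{\RR^3\setminus B}m\cdot\phi+4\pi\eps\tau\,m_B\cdot\phi_B\Big)+\int\nabla m:\nabla\phi=4\pi\eps\,\ell\cdot\phi_B
\end{equation}
for all $\phi\in H^1(\RR^3;\RR^3)$ that are constant on $B$. By uniqueness, $m$ depends only on $t$ and $R=|y|$. For $R>\eps$ the function $Rm$ solves the one-dimensional heat equation with zero initial datum. Thus
\begin{equation}\label{mform}
m(\cdot,R)=\frac\eps R\,h_{R-\eps}*m_B\qquad(R>\eps).
\end{equation}
In Laplace variables this gives $-\eps\partial_R\hat m(\eps^+)=(1+\eps\sqrt\lambda)\hat m_B$. The boundary condition contained in \eqref{heat} is $\tau\dot m_B-\eps\partial_Rm(\eps^+)=\ell$. Hence $m_B$ solves \eqref{BBO}, that is, $m_B=W$.

Define $q=\frac32\PP m$. Let $n=y/R$ and $\bar m(R)=3R^{-3}\int_0^R\sigma^2m(\sigma)\dd\sigma$. The radial field $\psi=\Delta^{-1}m$ satisfies $\psi'=R\bar m/3$ and $\psi''=m-\frac23\bar m$. From $\PP m=m-\nabla\Div\psi$ we therefore get
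\begin{equation}\label{qform}
q=(n\cdot\bar m)\,n+\tfrac12(I-n\otimes n)(3m-\bar m).
\end{equation}
So $q$ is even and equals $W$ in $B$. For $\vp\in\cV$, using $\frac32|B|+(\rho-1)|B|=6\pi\eps\tau$, we find
\[
(q,\vp)_\rho=\frac32\Big(\int_{\RR^3\setminus B}m\cdot\vp+4\pi\eps\tau\,W\cdot\vp_B\Big),\qquad \int\nabla q:\nabla\vp=\frac32\int\nabla m:\nabla\vp .
\]
As $m$ is radial, on the right-hand sides we may replace $\vp$ by its spherical mean, which equals $\vp_B$ on $B$. Then \eqref{heat} yields \eqref{qeq}.

\step{Step 2: Estimates.}
Lemma~\ref{lem:k} gives $\|k\|_{L^2_t}\le\tau^{-1/2}$, and \eqref{q1} follows from Young's inequality. Since $\int_0^Th_\sigma\lesssim e^{-\sigma}$, formula \eqref{mform} gives
\[
\|m(\cdot,R)\|_{L^p_t}\lesssim\eps d^{-1}e^{-R}\|W\|_{L^p_t},\qquad\text{and hence}\qquad \|\bar m(\cdot,R)\|_{L^p_t}\lesssim\eps\Gamma\|W\|_{L^p_t}.
\]
This proves \eqref{q2} and shows that $q$ is bounded.

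The first bound in \eqref{q3} is the energy identity for \eqref{qeq}, because $\|q(0)\|_\rho^2=6\pi\eps\tau|W_0|^2$. For the second we test \eqref{heat} with $\max\{R,\eps\}^2m$, after truncating the weight at infinity. We obtain
\[
\|R\nabla m\|_{L^2_tL^2}^2\lesssim\|m\|_{L^2_tL^2}^2+\eps^3K^2\lesssim\eps^2K^2 .
\]
It remains to note that $R|\nabla q|\lesssim R|\nabla m|+|m|+|\bar m|$, by \eqref{qform} and $\bar m'=3(m-\bar m)/R$.

Finally, for every $R>0$ we have $m(\cdot,R)/(\eps\mu_\eps)\to R^{-1}h_R*F$ in $L^2_t$, with the square integrable majorant $CR^{-1}e^{-R}$. Since $R^{-1}h_R(t)=4\pi G_t(y)$, the last claim follows.
\end{proof}

\subsection{Relative energy and the velocity of the ball}

Let $(v,X)$ be as in Theorem~\ref{main}. We put
\[
a(t,y)=u(t,X(t)+y),\qquad s=\cS a,\qquad \ell=\beta\Big(g-\frac{{\rm d}\bar a}{{\rm d}t}\Big),
\]
with $\bar a$ and $\bar\omega$ as in \eqref{defS}. Let $W$ and $q$ be given by Lemma~\ref{lem:q} for this $\ell$ and for $W_0$. We define
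\[
c=s+q,\qquad r=v-a-c,\qquad w=v-a=c+r,\qquad b=a-\bar a-W.
\]
Then $a+c\in\cT$, $r\in L^2_t\cV$ and $r(0)=r_0$. Moreover
\begin{equation}\label{Vdec}
V=\bar a+W+r_B,\qquad \|\partial_ta\|_{C^2}+|\dot{\bar\omega}|\lesssim1+|V|,\qquad |\ell|\lesssim\tau(1+|V|).
\end{equation}
The inequalities of Sobolev and Hardy give
\begin{equation}\label{hardy}
|r_B|\lesssim\eps^{-1/2}\|\nabla r\|_2,\qquad \|r/|y|\|_2\lesssim\|\nabla r\|_2,\qquad \|r\|_2\le\|r\|_\rho+C\eps\|\nabla r\|_2 .
\end{equation}
The terms that drive $r$ are
\[
J=\partial_ts+(\rho-1)\chi_B\,\dot{\bar\omega}\times y+(b\cdot\nabla)w+(w\cdot\nabla)a,\qquad N=((w-r_B)\cdot\nabla)w .
\]

\begin{prop}[Relative energy estimate]\label{prop1}
For all $\vp\in\cT$ and almost all $t$,
\begin{equation}\label{req}
\big[(r,\vp)_\rho\big]_0^t=\int_0^t\Big(\langle\partial_t\vp,r\rangle-\int\nabla r:\nabla\vp-\int(J+N)\cdot\vp\Big).
\end{equation}
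If $\eps_0$ is small enough, then
\begin{gather}
\|W\|_{L^\infty_t}+\|V\|_{L^2_t}\lesssim1,\qquad \|\ell\|_{L^2_t}+\tau^{1/2}|W_0|\lesssim\kappa,\label{apriori}\\
\|r\|_{L^2_tH^1}+\|J\|_{L^2_tH^{-1}}+\|J^\ev\|_{L^2_tL^2}\lesssim\eps\kappa.\label{rbound}
\end{gather}
\end{prop}

\begin{proof}
\step{Step 1: Relative energy inequality.}
The field $a$ solves $\partial_ta+((a-V)\cdot\nabla)a-\Delta a+\nabla p=0$, and $a+s=\bar a+\bar\omega\times y$ in $B$. Together with \eqref{S1} and \eqref{qeq}, this shows that $U=a+c$ satisfies
\begin{equation}\label{Ueq}
\langle\partial_tU,\vp\rangle+\int\nabla U:\nabla\vp=6\pi\eps\beta\,g\cdot\vp_B+\int\Big(\partial_ts+(\rho-1)\chi_B\,\dot{\bar\omega}\times y-((a-V)\cdot\nabla)a\Big)\cdot\vp
\end{equation}
for $\vp\in\cV$. Here $\ell$ was chosen so that the two terms containing ${\rm d}\bar a/{\rm d}t$ cancel. Since $b-r_B=a-V$, we have
\[
((v-V)\cdot\nabla)v-((a-V)\cdot\nabla)a=(b\cdot\nabla)w+(w\cdot\nabla)a+N .
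\]
Subtracting \eqref{Ueq} from \eqref{mom} gives \eqref{req}.

Next we write $\frac12\|r\|_\rho^2=\frac12\|v\|_\rho^2-(v,U)_\rho+\frac12\|U\|_\rho^2$. We use \eqref{energy}, then \eqref{mom} with $\vp=U$, and \eqref{Ueq} with $\vp=r$. For almost every time, $\int((v-V)\cdot\nabla)v\cdot U=-\int((v-V)\cdot\nabla)v\cdot r$. We arrive at
\begin{equation}\label{rei}
\frac12\|r(t)\|_\rho^2+\int_0^t\|\nabla r\|_2^2\le\frac12\|r_0\|_\rho^2-\int_0^t\!\int(J+N)\cdot r .
\end{equation}

\step{Step 2: Bounds up to a stopping time.}
Let $T'\le T$ be maximal with $\int_0^{T'}|r_B|^2\le1$. In this step all time norms are taken on $(0,T')$. By Lemma~\ref{lem:k} and \eqref{Vdec},
\[
|W(t)|\le|W_0|+\frac1\tau\int_0^t|\ell|\lesssim1+\int_0^t\big(|W|+|r_B|\big).
\]
Gr\"onwall's lemma gives \eqref{apriori} on $(0,T')$. Lemmas~\ref{lem:S} and \ref{lem:q} then yield
\begin{equation}\label{cb}
|b|\lesssim1,\qquad |c|\lesssim\frac\eps d,\qquad \|c\|_2\lesssim\eps,\qquad \|s\|_2\lesssim\eps^{5/2},\qquad \|W\|_{L^2_t}\lesssim\kappa,\qquad \|q\|_{L^2_tL^2}\lesssim\eps\kappa .
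\end{equation}

We split $J=J_1+J_2$, where
\begin{align*}
J_1&=\partial_ts+(\rho-1)\chi_B\,\dot{\bar\omega}\times y+((a-\bar a)\cdot\nabla)s+(s\cdot\nabla)a,\\
J_2&=-(W\cdot\nabla)s+(b\cdot\nabla)(q+r)+((q+r)\cdot\nabla)a .
\end{align*}
We have $\partial_ts=\cS\partial_ta$, $|a-\bar a|\lesssim d$, and $|\rho-1|\le9\tau/\eps^2$. So \eqref{S2} gives $|J_1|\lesssim\eps\tau(1+|V|)|y|^{-2}$. The function $|y|^{-2}$ lies in $L^{6/5}+L^2\subset H^{-1}$. Writing the first two terms of $J_2$ in divergence form, we conclude that
\begin{equation}\label{JH}
\|J\|_{H^{-1}}\lesssim e(t)+\|r\|_2,\qquad e(t):=\eps\tau(1+|V|)+\eps^{5/2}|W|+\|q\|_2,\qquad \|e\|_{L^2_t}\lesssim\eps\kappa .
\end{equation}
For the quadratic term, $\int N\cdot r=-\int((w-r_B)\cdot\nabla)r\cdot c$. Moreover $\|c\|_4^2\lesssim\|q\|_2+\eps^{7/2}\lesssim e$. By \eqref{hardy} and \eqref{cb},
\[
\Big|\int N\cdot r\Big|\le\big(\|c\|_4^2+\|c\|_\infty\|r\|_2+|r_B|\|c\|_2\big)\|\nabla r\|_2\lesssim\big(e+\|r\|_2+\eps^{1/2}\|\nabla r\|_2\big)\|\nabla r\|_2 .
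\]
We insert these bounds into \eqref{rei} and use the last inequality in \eqref{hardy}. For small $\eps$ the gradient terms can be absorbed, and Gr\"onwall's lemma gives $\|r\|_{L^2_tH^1}\lesssim\eps\kappa$. In particular $\|r_B\|_{L^2_t}\lesssim\eps^{1/2}\kappa<1$, so that $T'=T$. The bound for $J$ in $L^2_tH^{-1}$ follows from \eqref{JH}.

\step{Step 3: The even part of $J$.}
The term containing $\dot{\bar\omega}$ is odd. Differentiation reverses parity, so
\[
J_1^\ev=\partial_ts^\ev+(a^\od\cdot\nabla)s^\ev+((a^\ev-\bar a)\cdot\nabla)s^\od+(s^\ev\cdot\nabla)a^\od+(s^\od\cdot\nabla)a^\ev .
\]
Here $|a^\od|+|\nabla a^\ev|\lesssim\min\{d,1\}$ and $|a^\ev-\bar a|\lesssim\min\{d^2,1\}$. By \eqref{S2},
\[
|J_1^\ev|\lesssim\eps^4(1+|V|)d^{-2}+\eps^3d^{-2}\min\{d,1\},
\]
and therefore $\|J_1^\ev\|_{L^2_tL^2}\lesssim\eps^3\lesssim\eps\kappa$.

In $J_2$ we have $\|(W\cdot\nabla)s\|_{L^2_tL^2}\lesssim\eps^{3/2}\kappa$. Since $q$ is even, the even part of $(b\cdot\nabla)q$ is $(a^\od\cdot\nabla)q$. It is bounded by $C|y||\nabla q|$, which is controlled by \eqref{q3}. The other terms are bounded by $C(|q|+|r|+|\nabla r|)$. This proves \eqref{rbound}.
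\end{proof}

So far we only know $\|r_B\|_{L^2_t}\lesssim\eps^{1/2}\kappa$. To improve this, let $\zeta\in L^2_t$. We apply Lemma~\ref{lem:q} with $\ell=\zeta(T-\cdot)/(6\pi\eps)$ and zero initial slip, and reverse time. The result is an even field $\vp^\zeta\in\cT$ with $\vp^\zeta(T)=0$ and
\begin{equation}\label{adj}
-\langle\partial_t\vp^\zeta,\psi\rangle+\int\nabla\vp^\zeta:\nabla\psi=\zeta\cdot\psi_B\qquad\text{for all }\psi\in\cV .
\end{equation}

\begin{prop}[Velocity of the ball]\label{prop2}
For all $\zeta\in L^2_t$,
\begin{equation}\label{recip}
\Big|\int_0^T\zeta\cdot r_B+\int_0^T\!\int J^\ev\cdot\vp^\zeta\Big|\lesssim\eps^{3/2}\kappa\,\|\zeta\|_{L^2_t}.
\end{equation}
In particular, $\|r_B\|_{L^2_t}\lesssim\eps\kappa$.
\end{prop}

\begin{proof}
Let $\|\zeta\|_{L^2_t}=1$ and $\vp=\vp^\zeta$. By Lemma~\ref{lem:q},
\begin{equation}\label{phib}
\|\vp(\cdot,y)\|_{L^2_t}\lesssim\Gamma(y),\qquad \|\vp(\cdot,y)\|_{L^\infty_t}\lesssim\tau^{-1/2}\Gamma(y),\qquad \|\vp(0)\|_\rho+\|\nabla\vp\|_{L^2_tL^2}\lesssim\eps^{-1/2}.
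\end{equation}
From \eqref{req} with $t\to T$, \eqref{adj}, and the evenness of $\vp$, we get
\[
\int_0^T\zeta\cdot r_B=(r_0,\vp(0))_\rho-\int_0^T\!\int J^\ev\cdot\vp-\int_0^T\!\int N\cdot\vp .
\]
The first term on the right is $O(\eps^{3/2}\kappa)$. We expand $N$ into seven terms,
\[
N=((q-r_B)\cdot\nabla)q+(s\cdot\nabla)s+((q-r_B)\cdot\nabla)s+(s\cdot\nabla)q+(c\cdot\nabla)r+(r\cdot\nabla)c+((r-r_B)\cdot\nabla)r,
\]
and denote their integrals against $\vp$ by $I_1,\dots,I_7$.

The first term is odd, so $I_1=0$. The even part of the second is $(s^\od\cdot\nabla)s^\ev+(s^\ev\cdot\nabla)s^\od=O(\eps^7d^{-5})$. For the third, $\|q(\cdot,y)-r_B\|_{L^2_t}\lesssim\kappa$ for all $y$. Since $\Gamma\le1/d$, it follows that
\[
|I_2|\lesssim\eps^7\int d^{-6}\lesssim\eps^4,\qquad |I_3|\lesssim\kappa\eps^3\int d^{-4}\lesssim\eps^2\kappa .
\]
By \eqref{q3}, \eqref{rbound} and \eqref{cb},
\[
|I_4|\lesssim\eps^3\|d^{-3}\|_2\|\nabla q\|_{L^2_tL^2}\lesssim\eps^2\kappa,\qquad |I_5|\lesssim\eps\|d^{-2}\|_2\|\nabla r\|_{L^2_tL^2}\lesssim\eps^{3/2}\kappa .
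\]
In $I_6$ we integrate by parts and use Hardy's inequality:
\[
|I_6|\le\int_0^T\!\int|r||c||\nabla\vp|\lesssim\eps\|\nabla r\|_{L^2_tL^2}\|\nabla\vp\|_{L^2_tL^2}\lesssim\eps^{3/2}\kappa .
\]
Finally, the second bound in \eqref{phib}, together with \eqref{hardy} and $\kappa\lesssim\tau^{1/2}$, gives
\[
|I_7|\lesssim\tau^{-1/2}\int_0^T\big(\|r/|y|\|_2+|r_B|\big)\|\nabla r\|_2\lesssim\tau^{-1/2}\eps^{-1/2}(\eps\kappa)^2\lesssim\eps^{3/2}\kappa .
\]
As $\eps^4\lesssim\eps^2\kappa$, this proves \eqref{recip}. The last claim follows from \eqref{rbound} and $\|\vp\|_{L^2_tL^2}\lesssim1$.
\end{proof}

\subsection{Limit passage and conclusion}

We write $\bar u(t,x)=\fint_{\partial B}u(t,x+y)\dd S(y)$, so that $\bar a(t)=\bar u(t,X(t))$. With $\tilde u=u+\frac{\eps^2}6\Delta u$, Taylor's formula gives $\bar u-\tilde u=O(\eps^4)$ in $C^1([0,T]\times\RR^3)$.

\begin{prop}[Limit of the error]\label{prop3}
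Assume \eqref{regime}. Then \eqref{outer} has a unique solution $z\in L^2_tH^1$. It satisfies $J_*^\ev\in L^2_tL^2$ and $z^\ev\in L^2_tH^2$. Moreover, $V\to\dot X_*$ in $L^2_t$ and
\[
\frac{r_B}{\eps\tau}\rightharpoonup k_**Z\qquad\text{weakly in }L^2_t .
\]
\end{prop}

\begin{proof}
Note that now $\kappa=\tau$ and $\beta/\tau\to1-\theta/3$.

\step{Step 1: The trajectory and the correctors.}
Put $f_*=g-\ddt u(t,X_*)$. By \eqref{Vdec} and \eqref{Xstar},
\[
V-\dot X_*=\bar u(t,X)-u(t,X_*)+\beta k*\ddt\big(u(t,X_*)-\bar u(t,X)\big)+r_B+\big(\beta k*f_*-\tau_*W_*\big).
\]
The last two terms tend to zero in $L^2_t$, by Proposition~\ref{prop2} and Lemma~\ref{lem:k}. Since $|\beta k|\le2$, the others are bounded by $C\eps^2+C\int_0^t|V-\dot X_*|$. Gr\"onwall's lemma gives $V\to\dot X_*$ in $L^2_t$, and hence $X\to X_*$ uniformly.

It follows that $W/\tau\to W_*$ in $L^2_t$, that $b\to a_*$ in $L^2_tL^\infty$, and that $\nabla a\to\nabla a_*$ uniformly. By Lemmas~\ref{lem:q} and \ref{lem:S},
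\[
\frac q{\eps\tau}\to q_*\ \text{ in }L^2_tL^2,\qquad \frac s{\eps\tau}\to s_*\ \text{ in }L^\infty_tL^1_{\rm loc}.
\]

\step{Step 2: The equation for $z$.}
By \eqref{rbound}, along a subsequence $r/(\eps\tau)\rightharpoonup z$ in $L^2_tH^1$. The term of $J/(\eps\tau)$ containing $\dot{\bar\omega}$ is $O(\eps)$ in $L^2_tL^1$. Writing $(b\cdot\nabla)w$ in divergence form and using Step~1, we see that $J/(\eps\tau)\to J_*$ in distributions. By \eqref{rbound} the convergence is weak in $L^2_tH^{-1}$, and the even parts converge weakly in $L^2_tL^2$.

Let $\psi\in C_c^\infty([0,T)\times\RR^3;\RR^3)$ be solenoidal. We use $\psi_\eps=\psi+\cS\psi\in C^1([0,T];\cV)$ in \eqref{req} and divide by $\eps\tau$. By \eqref{S2}, the fields $\psi_\eps$, $\partial_t\psi_\eps$ and $\nabla\psi_\eps$ are uniformly bounded, and $\cS\psi\to0$ in $C^1([0,T];H^1)$. The initial term tends to zero. The excess density of the ball contributes at most
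\[
\frac{C|\rho-1|\,|B|^{5/6}}{\eps\tau}\|r\|_{L^2_tL^6}\lesssim\eps^{1/2}.
\]
Moreover $\|w\|_{L^2_tL^2}\lesssim\eps\tau+\eps^{5/2}$, so an integration by parts gives
\[
\frac1{\eps\tau}\Big|\int_0^T\!\int N\cdot\psi_\eps\Big|\lesssim\frac{\|w\|_{L^2_tL^2}^2+\|r_B\|_{L^2_t}\|w\|_{L^2_tL^2}}{\eps\tau}\to0 .
\]
Hence $z$ solves \eqref{outer}. The difference of two solutions solves a homogeneous linear problem with bounded coefficients $a_*$ and $\nabla a_*$, and vanishes by the energy estimate. So $z$ is unique and the whole sequence converges.

The even part satisfies $\partial_tz^\ev-\Delta z^\ev=-\PP J_*^\ev\in L^2_tL^2$ with zero initial value. Thus $z^\ev\in L^2_tH^2$ and
\begin{equation}\label{duhamel}
Z(t)=-\int_0^t\!\int G_{t-\sigma}(y)\,\PP J_*^\ev(\sigma,y)\dd y\dd\sigma .
\end{equation}

\step{Step 3: The limit of $r_B$.}
Fix $\zeta\in L^2_t$, and let $\eta$ be its image under the adjoint of the map $f\mapsto k_**f$. By Lemma~\ref{lem:k}, $6\pi\eps\,\vp^\zeta_B\to\eta$ in $L^2_t$. The last part of Lemma~\ref{lem:q}, with $\mu_\eps=1/(6\pi\eps)$, gives
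\[
\vp^\zeta\to\vp_*\ \text{ in }L^2_tL^2,\qquad \vp_*(\sigma)=\PP\int_\sigma^TG_{t-\sigma}\,\eta(t)\dd t .
\]
By \eqref{recip}, Step~2 and \eqref{duhamel},
\[
\frac1{\eps\tau}\int_0^T\zeta\cdot r_B\to-\int_0^T\!\int J_*^\ev\cdot\vp_*=\int_0^TZ\cdot\eta=\int_0^T(k_**Z)\cdot\zeta .\qedhere
\]
\end{proof}

\begin{lem}[Comparison with \eqref{MR}]\label{lem:comp}
Let $\|F\|_{L^2_t}\le\tau$. Equation \eqref{MR} with the additional force $6\pi\eps F$ has a unique solution $Y$ with data $(X_0,W_0)$. Put $\delta=X-Y$ and $f=\bar u(t,X)-\bar u(t,Y)$. Then
\begin{equation}\label{delta}
\delta(t)=\int_0^tf-\beta(k*f)(t)+\int_0^t(r_B-k*F)+O(\eps^2\kappa),
\end{equation}
and
\begin{equation}\label{delta2}
\|\dot\delta\|_{L^2_t}\lesssim\|r_B-k*F\|_{L^2_t}+\eps^2\kappa,\qquad \|\delta\|_{L^\infty_t}\lesssim\sup_t\Big|\int_0^t(r_B-k*F)\Big|+\eps^2\kappa .
\end{equation}
\end{lem}

\begin{proof}
Divided by $6\pi\eps$, the equation takes the form \eqref{BBO} for $W_Y=\dot Y-\tilde u(t,Y)$, with right-hand side
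\[
\beta\Big(g-\ddt\tilde u(t,Y)\Big)+F+E,\qquad E=\frac{2\eps^2}9\Big(\frac{Du}{Dt}-\ddt\tilde u(t,Y)-\frac{\eps^2}{30}\ddt\Delta u(t,Y)\Big).
\]
Since $\frac{Du}{Dt}-\ddt u=((u-\dot Y)\cdot\nabla)u$, we have $|E|\lesssim\eps^2|W_Y|+\eps^4$. Apart from $F$, the right-hand side is locally Lipschitz in $(Y,W_Y)$ and bounded by $C\tau(1+|W_Y|)$. By Lemma~\ref{lem:k} we obtain a Volterra equation whose kernel is at most $1/\tau$. Picard iteration and Gr\"onwall's lemma give a unique solution, with $\|W_Y\|_{L^\infty_t}\lesssim1$. Young's inequality then gives $\|W_Y\|_{L^2_t}\lesssim\kappa$.

We subtract $\dot Y=\tilde u(t,Y)+W_Y$ from $V=\bar a+W+r_B$. Using $\bar u-\tilde u=O(\eps^4)$ in $C^1$, we find
\[
\dot\delta=f-\beta k*\dot f+r_B-k*F+E',\qquad \|E'\|_{L^2_t}\lesssim\eps^2\kappa .
\]
Integration gives \eqref{delta}, because $f(0)=0$. Now $|f|\lesssim|\delta|$, $|\dot f|\lesssim|\delta|+|\dot\delta|$ and $|\beta k|\le2$. Gr\"onwall's lemma, applied to the last display and to \eqref{delta}, yields \eqref{delta2}.
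\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part $(a)$ follows from Proposition~\ref{prop2} and \eqref{delta2} with $F=0$. For $(b)$ take $F=\eps\tau Z$. By Proposition~\ref{prop3} and Lemma~\ref{lem:k}, $(r_B-k*F)/(\eps\tau)$ tends to zero weakly in $L^2_t$. Its primitives therefore tend to zero uniformly. By \eqref{delta2}, $(X-Y^\sharp)/(\eps\tau)$ is bounded in $H^1(0,T)$ and tends to zero uniformly, hence also weakly in $H^1(0,T)$.
\end{proof}

\section{Application to lift in shear flows}\label{sec:lift}

We now show that the correction $Z$ is really present. Let $u$ be odd in $x$, a property that the Navier--Stokes equations preserve, and let the ball start at the stagnation point $x=0$. For the corresponding formal short-time expansions in linear flows, see \cite{CMM}.

\begin{thm}\label{thm:lift}
Let $u$ be odd and $D=\DD u(0,0)$. Let $\rho>0$ and the constant vector $g$ be fixed, and let $X_0=W_0=0$. Let $(v,X)$ be finite energy weak solutions with well-prepared data, and let $Y$ solve \eqref{MR}. Then $\eps^{-3}(X-Y)$ converges uniformly on $[0,T]$ to a function $\Xi$, and
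\[
\Xi(t)=-\frac{14(\rho-1)}{135\sqrt\pi}\,t^{3/2}Dg+O(t^2)\qquad\text{as }t\to0 .
\]
In particular, if $\rho\ne1$ and $Dg\ne0$, the estimate in Theorem~\ref{main}$(a)$ cannot be improved.
\end{thm}

\begin{proof}
Here $\tau_*=0$, $X_*=0$ and $a_*=u$. The vector $W_*=(1-\theta/3)g$ is constant, and $\tau W_*=\beta g$. Let $A$ be the Jacobian matrix of $u(0,\cdot)$ at $0$. It is trace-free with symmetric part $D$.

\step{Step 1: Reduction to a linear flow.}
Since $u$ and $s_*$ are odd and $q_*$ is even,
\[
J_*^\ev=(u\cdot\nabla)(q_*+z^\ev)+((q_*+z^\ev)\cdot\nabla)u .
\]
We have $q_*=\frac32\PP m_*$ with $m_*=R^{-1}\operatorname{erfc}(R/2\sqrt t)\,W_*$. By \eqref{qform},
\[
|q_*|+|y||\nabla q_*|\lesssim|y|^{-1}\min\{1,t/|y|^2\}.
\]
The $L^2$ norm of the right-hand side is $O(t^{1/4})$. As $|u|\lesssim|y|$, the $H^1$ energy estimate for $z^\ev$ gives $\|z^\ev(t)\|_{H^1}\lesssim t^{3/4}$. Furthermore $|u-Ay|\lesssim(t+|y|)|y|$ and $|\nabla u-A|\lesssim t+|y|$. Altogether,
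\[
\|J_*^\ev(t)-j(t)\|_2\lesssim t^{3/4},\qquad j=(Ay\cdot\nabla)q_*+Aq_* .
\]
Since $\|G_t\|_2\lesssim t^{-3/4}$, replacing $J_*^\ev$ by $j$ in \eqref{duhamel} changes $Z(t)$ by $O(t)$.

\step{Step 2: Computation of the lift.}
Let $\xi$ be the Fourier variable, $n=\xi/|\xi|$ and $\Pi=I-n\otimes n$. At time $\sigma$ we have
\[
\hat q_*=6\pi\,\phi(|\xi|^2)\,\Pi W_*,\qquad \phi(\lambda)=\frac{1-e^{-\sigma\lambda}}\lambda .
\]
As $A$ is trace-free, the operator $Ay\cdot\nabla$ corresponds to $-(A^T\xi)\cdot\nabla_\xi$. Therefore
\[
\Pi\hat j=6\pi\Big(-2|\xi|^2\phi'\,(n\cdot An)\,\Pi+\phi\,(\Pi A^Tn)\otimes n+\phi\,\Pi A\Pi\Big)W_* .
\]
The mean of $(n\cdot An)\,n\otimes n$ over the unit sphere is $\frac2{15}D$. Hence the means of $(n\cdot An)\Pi$, $(\Pi A^Tn)\otimes n$ and $\Pi A\Pi$ are
\[
-\tfrac2{15}D,\qquad \tfrac13A^T-\tfrac2{15}D,\qquad \tfrac13A+\tfrac2{15}D,
\]
respectively. Using $\lambda\phi'=\sigma e^{-\sigma\lambda}-\phi$, we find that the spherical mean of $\Pi\hat j$ is
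\[
6\pi\Big(\tfrac4{15}\sigma e^{-\sigma|\xi|^2}+\tfrac25\phi(|\xi|^2)\Big)DW_* .
\]
We insert this into \eqref{duhamel} and obtain, up to an error $O(t)$,
\begin{align*}
Z(t)&=-\frac3\pi\int_0^t\!\int_0^\infty\Big(\frac4{15}\sigma R^2e^{-tR^2}+\frac25\big(e^{-(t-\sigma)R^2}-e^{-tR^2}\big)\Big)\dd R\dd\sigma\ DW_*\\
&=-\frac3\pi\Big(\frac1{30}+\frac15\Big)\sqrt{\pi t}\;DW_*=-\frac7{10}\sqrt{\frac t\pi}\;DW_* .
\end{align*}

\step{Step 3: Conclusion.}
By Theorem~\ref{main}$(a)$, $(X-Y)/(\eps\tau)$ is bounded in $H^1(0,T)$, and both $X$ and $Y$ tend to zero uniformly. We divide \eqref{delta}, with $F=0$, by $\eps\tau$. The term containing $\beta$ is then $O(\tau)$. By Proposition~\ref{prop3}, every uniform limit point $\Xi_0$ of $(X-Y)/(\eps\tau)$ solves
\[
\dot\Xi_0=(\Xi_0\cdot\nabla)u(t,0)+Z,\qquad \Xi_0(0)=0 .
\]
So the whole family converges, and $\Xi_0(t)=-\frac7{15\sqrt\pi}t^{3/2}DW_*+O(t^2)$. Since $\eps\tau W_*=\frac29(\rho-1)\eps^3g$, the formula for $\Xi$ follows. The last claim holds because $\eps\kappa$ is a constant multiple of $\eps^3$.
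\end{proof}

\begin{rmk}
Take an odd solenoidal $u(0,\cdot)\in C_c^\infty(\RR^3)$ that equals the simple shear $x_3e_1$ near the origin, and let $g=e_1$ and $\rho>1$. Then $Dg=e_3/2$. The ball runs ahead of the fluid, and compared with \eqref{MR} it drifts across the streamlines towards the slower side. This is the direction predicted by Saffman \cite{Saf}.
\end{rmk}

\end{document}
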